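# Boolean Circuits with an Unknown Eavesdropper: Perfect Privacy with Linear Overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Boolean circuit in which an eavesdropper reads $t$ wires whose locations are unknown to the designer. The transformation of Ishai, Sahai and Wagner makes this observation independent of the input at a cost of $O(t^2)$ gates per gate. We show that $\Theta(t)$ gates and $\Theta(t)$ random bits are necessary and sufficient to multiply two shared bits with perfect, composable privacy. Consequently every circuit of size $S$ has a perfectly private implementation of size $O(tS)$, which stays private when a constant fraction of the wires of every gadget is observed. The scheme replaces the independent randomization of all pairs of shares by one fictitious message of length $O(t)$. Its signal space is built from two subspaces with a one-dimensional common part, coupled through expanding maps of the circle.

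## I. Introduction

Ozarow and Wyner [1] studied the protection of a message from an eavesdropper who selects the symbols it observes. Ishai, Sahai and Wagner [2] posed the corresponding problem for computation, where the eavesdropper selects $t$ wires of a circuit. This *probing model* is the standard framework for masking against side-channel attacks. In [2] each bit is split into additive shares and each gate is replaced by a small circuit, or gadget. The gadget for AND uses $\Theta(t^2)$ gates and random bits.

Much work has gone into reducing these costs. Belaïd et al. [3] gave a binary multiplication gadget with $O(t\log t)$ random bits and a linear lower bound. Linear randomness was later obtained over fields whose size grows with $t$ [4]. Goyal, Ishai and Song [5] protect a whole circuit of size $S$ with $O(t\log(tS))$ random bits. These constructions do not reduce the quadratic number of operations.

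Quasilinear size is known with statistical privacy [2], over large fields [6], and after amortization over many gates [7]. Leakage of a fraction of all wires is treated in [8]–[10], with gadgets of at least quadratic size. To our knowledge it has remained open whether a Boolean multiplication gadget can have linear size, or even linear randomness.

In this paper we answer both questions affirmatively. Our use of shared randomness echoes the work of He, Khisti and Yener [11] on broadcasting in the presence of an unknown eavesdropper of bounded rank. They show that randomizing each codebook independently is wasteful. They split the signal space into a common subspace and two private subspaces, and use one fictitious message whose rate matches the eavesdropper's rank.

The gadget of [2] is wasteful in a similar way, since it draws a fresh bit for every pair of shares while the eavesdropper sees only $t$ bits. We use a single fictitious message of length $O(t)$, and let the common part of two subspaces carry the secret. The new difficulty is that the encoder of the fictitious message is itself observed.

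The closest work on the technical side concerns quantum LDPC codes. Our signal space is a fiber bundle code with a circle as its fiber, as in Hastings, Haah and O'Donnell [12] and Panteleev and Kalachev [13]. Our continuity argument is modelled on that of [13]. These papers twist the circle by rotations, which costs at least a logarithmic factor in their distance bounds. We use instead the projective maps behind the monotone expanders of Bourgain and Yehudayoff [14], [15]. Linear distance is also attained in [16], but our application needs a single logical bit and a linear-size circuit that inverts the syndrome map.

We borrow three further tools: multiplication through a pair of dual codes [17], the opening of masked operands [18], and refreshing along an expander graph [8].

Section II describes the model and Section III states the results. Section IV constructs the signal space. Sections V and VI prove the two main theorems, and Section VII concludes.

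Our results are asymptotic, and the constants are far too large for practical use. Optimality refers to the cost of one gadget and does not exclude savings from amortization. Our gadget is a general Boolean circuit. It lies outside the subclass studied in [3], whose members form all products of pairs of shares.

## II. System Model

A randomized circuit consists of Boolean gates of fan-in at most two and of random gates, which output independent uniform bits. Its size counts all gates, including inputs and random gates. Bits are added modulo two, and $\odot$ is the coordinatewise product.

A *multiplication gadget* has inputs $a_0,\dots,a_t$ and $b_0,\dots,b_t$, and outputs $c_0,\dots,c_t$. For all inputs and all random bits it must satisfy
$$\sum_i c_i=ab,\qquad\text{where } a=\sum_i a_i,\quad b=\sum_i b_i .$$

The gadget is *$t$-secure* if the following holds. Take any $t_1$ non-output wires and $t_2$ output wires with $t_1+t_2\le t$. Then there is a set $I$ with $|I|\le t_1$ such that, for fixed input shares, the joint law of these wires depends only on $(a_i,b_i)_{i\in I}$.

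*Remark 1:* This is the strong non-interference property of Barthe et al. [19], with one index set serving both operands. If $a$ and $b$ are shared uniformly and independently, it implies that any $t$ wires are independent of $(a,b)$.

An *implementation* of a circuit receives an independent uniform sharing of each input bit into $t+1$ shares. It always produces sharings of the correct output bits. A set of its wires is *private* if its joint law is the same for all unshared inputs. This is the stateless model of [2]. No wire of the implementation is protected.

## III. Main Results

**Theorem 1.** For every $t\ge1$ there is a $t$-secure multiplication gadget of size $O(t)$. Every $t$-secure multiplication gadget has at least $t$ random gates.

Thus the optimal size and the optimal randomness are both $\Theta(t)$. One gadget attains both, with the minimum number $t+1$ of shares.

**Theorem 2.** Every Boolean circuit of size $S$ has an implementation of size $O(tS)$, divided into $O(S)$ regions of $O(t)$ wires each, with the following properties.

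1. Every set of at most $t$ wires is private.
2. Every set with at most $t/3$ wires in each region is private.
3. There is an absolute constant $p_0>0$ such that, if each wire leaks independently with probability $p_0$, the leaked set is private except with probability $O(S2^{-t})$.

The first property improves the size $O(t^2S)$ of [2]. The second tolerates a constant fraction of adversarial probes in all regions at once. The third gives error $2^{-\kappa}$ at a constant leakage rate with size $O(S(\kappa+\log S))$.

## IV. Signal Space Decomposition

Both theorems rest on the following construction.

**Theorem 3.** There are constants $\eta>0$ and $C_0$ with the following property. For every integer $\ell\ge2$ there are binary matrices $H_1,H_2$, with $O(\ell)$ rows and $N$ columns, where $\ell\le N\le C_0\ell$. Their kernels $Z_1,Z_2$ contain vectors $u^*\in Z_1$ and $v^*\in Z_2$, and:

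- **(a)** $H_1H_2^{T}=0$, and all rows have weight at most $C_0$.
- **(b)** There are linear maps $R_i$, computable with $O(\ell)$ XOR gates, such that $H_iR_iH_i=H_i$.
- **(c)** $\langle u^*,v^*\rangle=1$, and $\langle u,v\rangle=\langle u,v^*\rangle\langle u^*,v\rangle$ for all $u\in Z_1$ and $v\in Z_2$.
- **(d)** Every $u\in Z_1$ with $\langle u,v^*\rangle=1$, and every $v\in Z_2$ with $\langle u^*,v\rangle=1$, has weight greater than $\eta\ell$.

### A. Expanding Maps and the Common Subspace

Identify the real projective line with $\mathbb T=\mathbb R/\mathbb Z$ by angle. Then $SL_2(\mathbb R)$ acts on $\mathbb T$ by orientation-preserving diffeomorphisms. We use the following restricted spectral gap theorem. It is the case of [15, Corollary C] for the projective line, and it originates in [14].

**Theorem 4** ([15]). Every neighbourhood of the identity in $SL_2(\mathbb R)$ contains a finite nonempty list $\mathcal G$ of rational matrices, closed under inversion and of even length, with the following property. The operator
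$$Af=\frac1{|\mathcal G|}\sum_{\gamma\in\mathcal G}\sqrt{\gamma'}\,(f\circ\gamma)$$
satisfies $\|Af\|_2\le\frac12\|f\|_2$ on the orthogonal complement of some finite-dimensional subspace of $L^2(\mathbb T)$.

Let $\gamma_1,\dots,\gamma_\Delta$ list all products of ten members of $\mathcal G$, with multiplicity. This list is closed under inversion, and $\Delta\ge1024$ is even. Choose the neighbourhood so small that $\frac12\le\gamma_e'\le2$ for all $e$. We also write $\gamma_e$ for a fixed increasing lift to $\mathbb R$, so that $\gamma_e(x+1)=\gamma_e(x)+1$.

Put $Tf=\Delta^{-1}\sum_e f\circ\gamma_e$. There is a constant $K$ such that
$$\|Tf\|_2\le\tfrac1{320}\|f\|_2+K\|f\|_1\qquad\text{for all } f\ge0. \tag{1}$$
Indeed, $Tf\le\sqrt2A^{10}f$ pointwise. The operator $A^{10}$ is the sum of an operator of norm at most $2^{-10}$ and a finite-rank operator $f\mapsto\sum_j\langle f,\xi_j\rangle\zeta_j$. Approximating the $\xi_j$ by bounded functions costs a further $2^{-10}$ in norm. Since $\sqrt2\cdot2^{-9}<1/320$, we obtain (1).

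Next choose subspaces $\mathcal C_1,\mathcal C_2\subset\mathbb F_2^\Delta$ with
$$\mathcal C_1+\mathcal C_2=\mathbb F_2^\Delta,\qquad \mathcal C_1\cap\mathcal C_2=\{0,w\},\quad w\ne0, \tag{2}$$
such that both subspaces and both duals have minimum distance at least $\Delta/10$.

To obtain them, take a uniformly random basis. Let $\mathcal C_1$ be spanned by its first $\Delta/2$ vectors and $\mathcal C_2$ by its last $\Delta/2+1$. Each of the four codes is a uniform subspace of dimension at most $\Delta/2+1$. At most $2^{0.47\Delta}$ vectors have weight below $\Delta/10$, so the failure probability is at most $8\cdot2^{-0.03\Delta}<1$.

Thus $\mathbb F_2^\Delta$ splits into a common line and two private subspaces. Fix a linear rule that writes each $y\in\mathbb F_2^\Delta$ as $y^{(1)}+y^{(2)}$ with $y^{(i)}\in\mathcal C_i$. None of these objects depends on $\ell$.

### B. A Rigidity Lemma

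Step functions are right-continuous and have finitely many jumps in each bounded interval. Periodic means of period one. Measures and norms of periodic objects are taken over one period. For $B:\mathbb R\to\mathbb F_2^\Delta$ define $\tilde B$ by $\tilde B_e=B_e\circ\gamma_e^{-1}$.

Let $K'=320\cdot512K$, and fix $\eta>0$ with
$$25K'\sqrt\eta<1,\qquad(12800\Delta+1)\eta<1. \tag{3}$$

**Lemma 1.** Let $B$ be a step function for which $B(x+1)+B(x)$ is constant. Let $E,\tilde E$ be periodic sets of measure at most $\eta$. Suppose that distinct values taken by $B$ outside $E$ differ in at least $\Delta/10$ coordinates, and likewise for $\tilde B$ outside $\tilde E$. Then $B$ is periodic, and it equals a constant outside a set of measure at most $6400\eta$.

*Proof.* For $s>0$ let $k_s(r)=s^{-1}(1+|r|/s)^{-3}$, which is a probability density. Define the periodic function
$$p_s(x)=\int_{\mathbb R}\mathbf 1[B(x)\ne B(x')]\,k_s(x-x')\,dx',$$
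and define $\tilde p_s$ from $\tilde B$ in the same way. Let $D(r)$ be the measure of $\{x:B(x)\ne B(x+r)\}$.

Suppose $|r|\le s$ and $B(x)\ne B(x+r)$. Every $B(x')$ differs from one of these two values, and $k_s(x+r-x')\ge k_s(x-x')/8$. Hence $p_s(x)+p_s(x+r)\ge1/8$, and so $p_s(x)^2+p_s(x+r)^2\ge1/128$. Integration gives
$$D(r)\le256\|p_s\|_2^2\qquad(|r|\le s). \tag{4}$$
Since $D$ is subadditive, $D(r)\le256(1+|r|/s)\|p_s\|_2^2$ for every $r$. Therefore
$$\|p_s\|_1=\int D(r)k_s(r)\,dr\le512\|p_s\|_2^2 . \tag{5}$$
The same bound holds for $\tilde p_s$.

By hypothesis,
$$\mathbf 1[B(x)\ne B(x')]\le\mathbf 1_E(x)+\mathbf 1_E(x')+\frac{10}\Delta\sum_e\mathbf 1[\tilde B(\gamma_ex)\ne\tilde B(\gamma_ex')].$$
The bounds on $\gamma_e'$ give $k_s(x-x')\le8k_s(\gamma_ex-\gamma_ex')$ and $dx'\le2\,d(\gamma_ex')$. Integrating against $k_s(x-x')\,dx'$ yields
$$p_s\le\mathbf 1_E+k_s*\mathbf 1_E+160\,T\tilde p_s . \tag{6}$$
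The list of maps is closed under inversion, so (6) also holds with the roles of $B$ and $\tilde B$ exchanged.

Put $m(s)=\max(\|p_s\|_2,\|\tilde p_s\|_2)$. By (1), (5) and (6), we have $m\le2\sqrt\eta+m/2+160\cdot512Km^2$. That is,
$$m(s)\le4\sqrt\eta+K'm(s)^2 .$$
By (3), this excludes the value $m(s)=5\sqrt\eta$. The function $m$ is continuous, because $s\mapsto k_s$ is continuous in $L^1(\mathbb R)$. It tends to zero as $s\to0$, by dominated convergence. Hence $m(s)<5\sqrt\eta$ for all $s$.

Now (4) gives $D(r)\le6400\eta<1$ for all $r$. Taking $r=1$ shows that $B$ is periodic. Averaging over $r\in[0,1]$ gives a point $x_0$ such that $B=B(x_0)$ outside a set of measure at most $6400\eta$. ∎

### C. Construction

Let $P=\{0,1/\ell,\dots,(\ell-1)/\ell\}\subset\mathbb T$ and $P_e=P\cup\gamma_e^{-1}(P)$. Each of these sets cuts $\mathbb T$ into half-open arcs. An arc of $P_e$ has length at most $1/\ell$, and so does its image under $\gamma_e$. Every arc of $P$ or of $\gamma_e^{-1}(P)$ consists of at most three arcs of $P_e$.

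For a step function $F$, write $\partial F(x)=F(x)+F(x^-)$ for its jump at $x$.

The *signal space* consists of the triples $(q,f,g)$ in which

- $q=(q_1,\dots,q_\Delta)$, and $q_e:\mathbb T\to\mathbb F_2$ is constant on each arc of $P_e$;
- $f:P\to\mathcal C_1$ and $g:P\to\mathcal C_2$, both extended by zero to $\mathbb T$.

As coordinates we take the values of $q_e$ on its arcs and the coefficients of $f(p)$ and $g(p)$ in fixed bases. The dimension $N$ lies between $\ell$ and $(3\Delta+1)\ell$.

Define
$$H_1(q,f,g)=\big(\partial q_e+f_e+g_e\circ\gamma_e\big)_{e},$$
where component $e$ is a function on $P_e$. For $F:\mathbb T\to\mathcal C_1$ and $G:\mathbb T\to\mathcal C_2$ constant on the arcs of $P$, define
$$M(F,G)=\big((F_e+G_e\circ\gamma_e)_e,\ \partial F,\ \partial G\big),\qquad H_2=M^T .$$

Since $\gamma_e$ is increasing, $\partial(G_e\circ\gamma_e)=(\partial G_e)\circ\gamma_e$. Thus $H_1M=0$. The rows of $H_1$ and the columns of $M$ have weight at most $C_0=3\Delta+2$. This proves (a).

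*The map $R_1$.* Given functions $\sigma_e$ on $P_e$, let $y_e$ be the sum of the values of $\sigma_e$. Set $f(0)=y^{(1)}$ and $g(0)=y^{(2)}$, and let $f$ and $g$ vanish elsewhere. Then $\sigma_e+f_e+g_e\circ\gamma_e$ has total zero, so its running sums define a function $q_e$ with exactly these jumps. This takes $O(\ell)$ XOR gates and gives $H_1(q,f,g)=\sigma$.

*The map $R_2$.* Define a linear map $\Lambda$ on the signal space as follows. For $x\in[0,1)$ put
$$F(x)=\sum_{0<p\le x}f(p),\qquad G(x)=\sum_{0<p\le x}g(p).$$
Let $y_e=q_e(0)+F_e(0)+G_e(\gamma_e(0))$, and set $\Lambda(q,f,g)=(F+y^{(1)},G+y^{(2)})$. This also takes $O(\ell)$ XOR gates.

Let $u=(q,f,g)\in Z_1$. Summing the checks over each $P_e$ gives $\sum_pf(p)=\sum_pg(p)$. By (2), this sum lies in the common line. Write it as $\phi(u)w$.

If $\phi(u)=0$, then $\partial F=f$ and $\partial G=g$. The function $q_e+F_e+G_e\circ\gamma_e$ then has no jumps, so it equals $y_e$ everywhere. Hence $M\Lambda u=u$. Conversely, $\phi$ vanishes on the image of $M$. We conclude that
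$$\operatorname{im}M=\ker\phi,\qquad M\Lambda M=M. \tag{7}$$
Take $R_2=\Lambda^T$. By the transposition principle [20, Ch. 13], transposing a linear map increases its XOR count by at most its number of outputs. This proves (b).

*The vectors $u^*$ and $v^*$.* Let $x_e\in[0,1)$ represent $\gamma_e^{-1}(0)$. Define $u^*$ by $q_e=w_e\mathbf 1_{[0,x_e)}$ and $f(0)=g(0)=w$, with $f$ and $g$ zero elsewhere. Then $u^*\in Z_1$ and $\phi(u^*)=1$.

Choose $v^*$ with $\langle u,v^*\rangle=\phi(u)$ on $Z_1$. By (7), $v^*$ lies in $(\operatorname{im}M)^\perp=Z_2$. For $u\in Z_1$, the vector $u+\phi(u)u^*$ lies in $\operatorname{im}M$ and is therefore orthogonal to $Z_2$. This proves (c).

### D. Distance

Suppose that $u=(q,f,g)\in Z_1$ has weight at most $\eta\ell$. Extend $q,f,g$ periodically. Choose step functions $B:\mathbb R\to\mathcal C_1$ and $G:\mathbb R\to\mathcal C_2$ with jumps $f$ and $g$ respectively. Then $B(x+1)=B(x)+\phi(u)w$.

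Since $H_1u=0$, each function $q_e+B_e+G_e\circ\gamma_e$ is constant. Hence $\tilde B$ lies in a single coset of $\mathcal C_2$ outside $\tilde E=\bigcup_e\gamma_e(\operatorname{supp}q_e)$, a set of measure at most $\eta$. Lemma 1 applies with $E=\emptyset$. So $B$ is periodic, and $\phi(u)=0$.

Suppose next that $v\in Z_2$ has weight at most $\eta\ell$. Its coordinates specify a set of arcs of each $P_e$. They also specify linear functionals $f'_p$ on $\mathcal C_1$ and $g'_p$ on $\mathcal C_2$, for $p\in P$. Extend these data periodically. Let $B_e:\mathbb R\to\mathbb F_2$ jump exactly at the midpoints of the selected arcs of $P_e$. Then $B(x+1)+B(x)$ is constant.

For $z\in\mathcal C_1$ and consecutive points $p,p'\in\ell^{-1}\mathbb Z$, orthogonality of $v$ to $M(z\mathbf 1_{[p,p')},0)$ reads
$$\langle B(p)+B(p'),z\rangle+f'_p(z)+f'_{p'}(z)=0 .$$
The same computation applies to $\mathcal C_2$ and $\tilde B$. Hence the functionals
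$$\theta_1=\langle B(p),\cdot\rangle+f'_p\ \text{ on }\mathcal C_1,\qquad\theta_2=\langle\tilde B(p),\cdot\rangle+g'_p\ \text{ on }\mathcal C_2$$
do not depend on $p$.

Let $E$ be the union of the intervals $[p,p')$ that contain a jump of $B$ or have $f'_p\ne0$. Define $\tilde E$ in the same way from $\tilde B$ and $g'$. Both sets have measure at most $\eta$. Outside $E$, the vector $B(x)$ represents $\theta_1$, so it lies in a single coset of $\mathcal C_1^\perp$. Outside $\tilde E$, the vector $\tilde B(x)$ represents $\theta_2$, so it lies in a single coset of $\mathcal C_2^\perp$.

By Lemma 1, $B$ is periodic and equals a constant $\bar B$ outside measure $6400\eta$. Then $\tilde B=\bar B$ outside measure $12800\Delta\eta$. By (3), $\bar B$ represents both $\theta_1$ and $\theta_2$, so they agree on the common vector $w$. Using the periodicity of $B$,
$$\langle u^*,v\rangle=\sum_ew_e\big(B_e(0)+B_e(x_e)\big)+f'_0(w)+g'_0(w)=\theta_1(w)+\theta_2(w)=0 .$$
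This proves (d), and with it Theorem 3. ∎

## V. Proof of Theorem 1

We illustrate the scheme on a small code before treating general $t$.

### A. A Motivating Example: The $[7,4]$ Hamming Code

Let $u,v$ be independent uniform Hamming codewords, and let $\phi$ denote parity. Then $\langle u,v\rangle=\phi(u)\phi(v)$. Moreover, any two coordinates of $u$ are independent of $\phi(u)$.

Publish $\alpha=a+\phi(u)$ and $\beta=b+\phi(v)$. The codewords $u+\alpha\mathbf 1$ and $v+\beta\mathbf 1$ have parities $a$ and $b$. Their seven coordinatewise products are therefore shares of $ab$. The one fictitious message $(u,v)$ masks every product, and no cross terms are formed.

It remains to generate $u$ without exposing $\phi(u)$. Adding a random multiple of $\mathbf 1$ to an even codeword fails, since that multiple is a wire. We instead draw an arbitrary vector, publish its syndrome, and subtract a correction computed from the syndrome alone. Sparse checks make the first step harmless, and the second step involves only public data. Theorem 3 lets us do this with linear distance and linear size.

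### B. Achievability

There are constants $d,\varepsilon>0$ such that every $N$ admits a graph on $N$ vertices with maximum degree at most $d$, in which every set $U$ with $|U|\le N/2$ has at least $\varepsilon|U|$ outside neighbours [21].

Put $C_1=(1+1/\varepsilon)C_0$. Fix an integer $L\ge\max(4C_1,C_1/\eta)$, and apply Theorem 3 with $\ell=L(t+1)$. Place such a graph on the $N$ coordinates, which we call nodes. Partition the nodes into blocks $J_0,\dots,J_t$ of size at least $L$.

For $y\in\mathbb F_2^N$, the operation $\mathrm{Ref}(y)$ draws a fresh bit for each edge and adds it to both endpoints. It preserves the sum of the coordinates. The gadget has four steps.

1. *Splitting.* Draw bits $(\bar a_j)_{j\in J_i}$ uniformly subject to having sum $a_i$, for each $i$. Obtain $\bar b$ in the same way.
2. *Fictitious message.* Draw $\omega_1,\omega_2\in\mathbb F_2^N$ uniformly. Compute $\sigma_i=H_i\omega_i$ row by row, and put
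$$u=\omega_1+R_1\sigma_1,\qquad v=\omega_2+R_2\sigma_2 .$$
3. *Opening.* Compute $y=\mathrm{Ref}(\bar a+v^*\odot u)$ and $y'=\mathrm{Ref}(\bar b+u^*\odot v)$. Let $\alpha=\sum_jy_j$ and $\beta=\sum_jy'_j$.
4. *Multiplication.* Compute $z=\mathrm{Ref}\big((u+\alpha u^*)\odot(v+\beta v^*)\big)$, and output $c_i=\sum_{j\in J_i}z_j$.

The size is $O(N)=O(t)$.

By (b), $\omega_1\mapsto(u,\sigma_1)$ is a bijection from $\mathbb F_2^N$ onto $Z_1\times\operatorname{im}H_1$. Hence $u$ is uniform on $Z_1$ and independent of $\sigma_1$. Likewise $v$ is uniform on $Z_2$ and independent of $\sigma_2$.

We have $\alpha=a+\langle u,v^*\rangle$ and $\beta=b+\langle u^*,v\rangle$. Property (c) now gives
$$\sum_ic_i=\langle u+\alpha u^*,\,v+\beta v^*\rangle=ab,$$
so the gadget is correct.

### C. Side Information at the Eavesdropper

Call $(\sigma_1,\sigma_2,y,y')$ the *public data*. The *data at node $j$* are $\bar a_j,\bar b_j,u_j,v_j$ and the random bits on the edges at $j$ in all three uses of $\mathrm{Ref}$.

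Since $(\omega_1)_j=u_j+(R_1\sigma_1)_j$, and similarly for $\omega_2$, each non-output wire can be assigned one of three types:

- **Type 1:** a function of the bits $\bar a_j,\bar b_j$ in one block. This includes the inputs.
- **Type 2:** a function of the public data and of the data at no more than $C_0$ nodes.
- **Type 3:** a partial sum of the bits $z_j$ in one block.

Suppose the eavesdropper reads $n_1,n_2,n_3$ wires of these types and $t_2$ outputs. Here $t_1=n_1+n_2+n_3$ and $t_1+t_2\le t$. Let $Q_0$ be the set of nodes involved in the type 2 wires. Then $(1+1/\varepsilon)|Q_0|\le C_1n_2\le N/4$.

Delete $Q_0$ from the graph. A union of the remaining components has all its outside neighbours in $Q_0$. If such a union has at most $N/2$ nodes, it therefore has at most $|Q_0|/\varepsilon\le N/4$ nodes.

Some component has more than $N/2$ nodes. Otherwise each has at most $N/4$ nodes, and adding them one at a time would produce a union of size in $(N/4,N/2]$. Let $Q\supseteq Q_0$ be the complement of the large component. Then
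$$|Q|\le C_1n_2\le\eta\ell . \tag{8}$$
Since $L\ge C_1$, at most $n_2$ blocks are contained in $Q$.

Let $I$ index the blocks that are contained in $Q$ or involved in a type 1 probe. Then $|I|\le n_1+n_2\le t_1$.

At most $n_2+n_3+t_2\le t$ blocks are contained in $Q$, involved in a type 3 probe, or have their output probed. Choose one of the remaining blocks, and in it a node $j_0\notin Q$.

We give the eavesdropper the following variables, which determine every probed wire:

- $V_1$: the bits $\bar a_j,\bar b_j$ for $j\in Q\cup\bigcup_{i\in I}J_i$;
- $V_2$: $\sigma_1,\sigma_2,u_Q,v_Q$ and all random bits on edges that meet $Q$;
- $V_3$: the bits $\alpha,\beta$;
- $V_4$: the vectors $y,y'$;
- $V_5$: the bits $z_j$ for $j\ne j_0$.

### D. Secrecy Analysis

We show that $V_1,\dots,V_5$ can be sampled in turn from $(a_i,b_i)_{i\in I}$ alone.

Every block not indexed by $I$ has a node outside $Q$. The bits of such a block that appear in $V_1$ are thus uniform and independent. So the law of $V_1$ depends only on $(a_i,b_i)_{i\in I}$. The variable $V_2$ is independent of $\bar a,\bar b$ and has a fixed law.

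Next, $\langle u,v^*\rangle$ is uniform and independent of $u_Q$. Otherwise some vector $\hat v$ supported on $Q$ would satisfy $\langle\cdot,\hat v\rangle=\langle\cdot,v^*\rangle$ on $Z_1$. Then $\hat v+v^*\in Z_1^\perp\subseteq Z_2$ by (a), and $\langle u^*,\hat v\rangle=1$. This contradicts (d) and (8).

The symmetric argument applies to $\langle u^*,v\rangle$. Hence $V_3$ is uniform given $\bar a,\bar b$ and $V_2$.

For the last two variables, recall that the complement of $Q$ induces a connected graph. Adding fresh edge bits on a connected graph adds a uniform vector of even weight. Therefore, given the input of $\mathrm{Ref}$ and the bits on edges meeting $Q$, its output outside $Q$ is uniform subject to the total sum.

It follows that $y$ and $y'$ are determined on $Q$ by $V_1$ and $V_2$. Outside $Q$ they are independent and uniform subject to the totals $\alpha$ and $\beta$. This specifies the law of $V_4$ given the preceding variables.

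Finally, $z_Q$ is determined by $V_2$ and $V_3$. The other coordinates of $z$ are uniform subject to one parity constraint, and omitting $z_{j_0}$ removes that constraint. This specifies the conditional law of $V_5$. The gadget is therefore $t$-secure.

### E. Converse

Take any $t$-secure gadget. Fix one input with $ab=0$ and one with $ab=1$. Applying the definition with $t_1=0$ shows that the two output laws agree on every $t$ coordinates.

All Fourier coefficients of their difference thus vanish, except for the full parity. The difference is a multiple of $(-1)^{c_0+\dots+c_t}$. One law is supported on even vectors and the other on odd vectors, so each is uniform on $2^t$ points. This requires at least $t$ random gates, which completes the proof of Theorem 1. ∎

## VI. Proof of Theorem 2

Rewrite the circuit with $O(S)$ NAND gates so that each value is read by at most two gates. Replace each gate by the gadget of Theorem 1, with $c_0$ complemented. This modification preserves $t$-security.

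Assign one region to each input sharing, and one to the wires computed by each gadget. Let $t_\nu$ be the number of probes in region $\nu$. Under the hypothesis of either part 1 or part 2,
$$t_\nu+\sum_{\nu'\text{ reads }\nu}t_{\nu'}\le t\qquad\text{for every }\nu. \tag{9}$$

Following the composition method of [19], we process the gadgets in reverse topological order. When gadget $\nu$ is reached, each gadget $\nu'$ that reads it has requested at most $t_{\nu'}$ of its output shares. This also holds if $\nu$ supplies both operands of $\nu'$, because they use the same index set.

By (9), $t$-security applies to these requests together with the probes in $\nu$. Given all earlier wires, their joint law depends on at most $t_\nu$ shares of each operand. Gadget $\nu$ requests those shares in turn.

At the end, (9) shows that at most $t$ shares of each input are requested or probed. These shares are uniform and independent, whatever the input. Parts 1 and 2 follow.

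For part 3, each region has at most $Ct$ wires for an absolute constant $C$. This remains true if every use of a value counts as a separate wire. With $p_0=1/(72C)$, the probability that more than $t/3$ of them leak is at most $(9Cp_0)^{t/3}=2^{-t}$. A union bound over the regions and part 2 finish the proof. ∎

## VII. Conclusion

A perfectly private and composable multiplication of shared bits costs $\Theta(t)$ gates and $\Theta(t)$ random bits. This gives private circuits with linear overhead that tolerate a constant leakage rate. The saving comes from using one fictitious message for all products, generated so that every wire of its encoder is local up to public data.

Several questions remain. A construction with moderate constants would probably need a combinatorial replacement for Theorem 4. It is also natural to ask whether all gadgets can share one short seed, in the manner of [5], while the size stays $O(tS)$. Finally, we have treated only a passive eavesdropper, and the cost of also tolerating faults is not determined here.
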